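# The optimal linear height inequalities for curves over complex function fields

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper determines the best constants in the linear height inequalities for algebraic points on semistable curves over complex function fields.

Let $f:S\to C$ be a relatively minimal fibration of genus $g\ge2$, from a smooth complex projective surface to a curve of genus $b$. Let $s$ be the number of singular fibers, and put $k=\mathbb C(C)$. An algebraic point $P\in S(\bar k)$ gives a horizontal curve $E_P$ with normalization $\widetilde E_P$. Its height and discriminant are
$$h_K(P)=\frac{K_{S/C}E_P}{[k(P):k]},\qquad d(P)=\frac{2g(\widetilde E_P)-2}{[k(P):k]}.$$
The earlier bounds closest to ours are the following.

| Source | Bound |
|---|---|
| Vojta [Vo2] | $h_K(P)\le(2+\epsilon)d(P)+O_\epsilon(1)$ |
| Tan [Ta], semistable | $h_K(P)\le(2g-1)(d(P)+s)-K^2_{S/C}$ |
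| Tan [Ta], non-semistable | $h_K(P)<(2g-1)(d(P)+3s)-K^2_{S/C}$ |
| McQuillan, Yamanoi ([Ga], [Ya]) | $h_K(P)\le(1+\epsilon)d(P)+O_\epsilon(1)$ |
| Liu–Zhang–Zhang [LZZ] | $h_K(P)\le d(P)+O(\sqrt{1+\max(d(P),0)})$ |

There is also a topological bound. The Milnor–Wood inequality controls the self-intersection of a section of a surface bundle [Mo]; for Lefschetz fibrations see [Sm], [Ba], [Ha1]. This argument leads to $h_K(P)\le d(P)+s$, the case $\tau=0$ below, for which we claim no novelty. Our aim is to find exactly how much $K^2_{S/C}$ lowers the height. For real $\tau\ge0$, put
$$\gamma(\tau)=\tfrac53(g-1)\tau+\max\left\{1-\tfrac\tau3,\ \tfrac12\right\}.$$

**Theorem A.** *Let $f$ be non-trivial, let $P$ be an algebraic point, and let $\tau\ge0$. If $f$ is semistable, then*
$$h_K(P)\le\gamma(\tau)(d(P)+s)-\tau K^2_{S/C}.$$
*In particular,*
$$h_K(P)\le\frac{5g-3}{3}(d(P)+s)-K^2_{S/C},\qquad h_K(P)\le\frac{5g-4}{2}(d(P)+s)-\frac32K^2_{S/C}.$$
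*For every $g\ge2$ and every $\tau\ge0$, equality holds for a rational point on some non-isotrivial semistable fibration of genus $g$.*

*If $f$ has $s'>0$ non-semistable fibers, then*
$$h_K(P)<\gamma(\tau)(d(P)+s)+\bigl(1+(4g-4)\tau\bigr)s'-\tau K^2_{S/C}.$$

Thus the optimal replacement for Tan's $2g-1$ is $(5g-3)/3$. His extra term $(4g-2)s$ in the non-semistable case becomes $(4g-3)s'$. We do not claim that the coefficient of $s'$ is optimal, and we do not classify the cases of equality.

The essential case is $\tau=3/2$. It comes from an inequality for any number of points.

**Theorem B.** *Let $f$ be semistable, and let $D$ be a reduced horizontal divisor of degree $n\ge0$ over $C$. Let $\Sigma\subset C$ be a finite set outside which $f$ is smooth and $D\to C$ is étale. Assume $\chi:=2b-2+|\Sigma|\ge0$. Then*
$$2K_{S/C}D+3K^2_{S/C}\le(5g-5+n)\chi .$$
*Equality occurs with $\chi>0$ for every $g\ge2$ and every $n$.*

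For $D=E_P$ this reads
$$h_K(P)\le\Bigl(\frac12+\frac{5g-5}{2n}\Bigr)\chi-\frac3{2n}K^2_{S/C}.$$
For $n$ disjoint sections, Theorem B and the case $\tau=0$ give $(K_{S/C}+D)^2\le\frac13(5g-5+2n)\chi$, where Liu [Li] has the coefficient $2g-2+n$.

The case $n=0$ improves Vojta's canonical class inequality [Vo1] by the factor $5/6$. For Kodaira fibrations, a uniform factor less than $1$ was obtained in [K1], [K2]. Applying the case $n=0$ to a double cover branched along $D$ would give the limiting coefficient $5/9$ in the last display, instead of $1/2$. So the height inequality needs an argument of its own.

The proof has two steps. We first express $K^2_{S/C}$ and the heights as sums over the triangles of a triangulation of $C$. Each term depends on three ideal triangulations of a fiber. We then bound each term by the Poincaré–Hopf formula, applied to the part of the fiber where the three triangulations are negatively ordered.

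The use of the circle at infinity goes back to Morita [Mo], and Hamenstädt [Ha2] applied it to the signature. Lemma 2.1 is a form of the pentagon relation, whose connection with the first Mumford–Morita–Miller class is known (cf. [Ig], [FK]). The base changes follow [Ta]. The extremal examples are Teichmüller curves, whose intersection numbers are known ([CM], [EKZ]).

## 1. Preliminaries

We call a fibration *nodal* if its total space is smooth and its fibers are reduced nodal curves. Thus semistable means nodal and relatively minimal. After a finite base change, a nodal fibration acquires only singularities of type $A_r$. The minimal resolution is again nodal, and its relative canonical divisor is the pullback of $K_{S/C}$.

Let $\Sigma$ contain the critical values, put $C^0=C\setminus\Sigma$, and assume $\chi=2b-2+|\Sigma|\ge0$. A *$\Sigma$-base change* is a finite base change that is étale over $C^0$. It multiplies $\chi$, $K^2_{S/C}$ and $K_{S/C}D$ by its degree. For every $e$, there is one of degree at least $e$ whose ramification indices over $\Sigma$ are all divisible by $e$ (cf. [Ta], Lemma 1.2).

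**Lemma 1.1.** *Let $f$ be nodal, and let $D=E_1+\dots+E_n$ be a sum of disjoint sections. Suppose $K_{S/C}+\frac23D$ is nonnegative on all fiber components. After a $\Sigma$-base change, there is a semistable fibration $f':S'\to C$, smooth over $C^0$, with sections $E_i'$ and a fiberwise action of a finite group $H$ of order $m$, such that:*

(i) *Over $C^0$ we have $S=S'/H$. The quotient map has index $3$ along $D$, is unramified elsewhere, and takes $E_i'$ to $E_i$.*

(ii) *$K^2_{S'/C}=m\left(K^2_{S/C}+\frac89K_{S/C}D\right)$ and $K_{S'/C}E_i'=\frac13K_{S/C}E_i$.*

(iii) *The monodromy of $f$ on first homology with coefficients in $\mathbb Z/3$ is trivial.*

*Proof.* This is the Kodaira–Parshin construction. Give $D$ orbifold order $3$. The orbifold fundamental group of a general fiber has a torsion-free characteristic subgroup $\Gamma$ of finite index. Let $H$ be the quotient. The orbifold fundamental group of $f^{-1}(C^0)$ modulo $\Gamma$ is an extension of $\pi_1(C^0)$ by $H$. Since $\pi_1(C^0)$ is free or a surface group, this extension is a direct product over a subgroup of finite index. So a $\Sigma$-base change gives the cover over $C^0$, the sections $E_i'$, and (iii).

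Make a further base change with ramification indices divisible by $m$, and normalize the unresolved pullback of $S$ in the cover. By Abhyankar's lemma there is no ramification along fiber components. Over a node $zw=t^r$ the cover has the form $z'w'=t^{r/j}$. Hence its fibers are nodal, and its relative canonical divisor is the pullback of $K_{S/C}+\frac23D$. Its minimal resolution $S'$ is therefore semistable. Finally, (ii) follows from $E_i^2=-K_{S/C}E_i$. **Q.E.D.**

Now let $Y=\mathbb H/\Gamma$ be a closed oriented hyperbolic surface, and put $N=4g(Y)-4$.

**Definition 1.2.** Take a nonempty family of disjoint oriented simple closed geodesics on $Y$. Choose an ideal triangulation of each complementary piece, regarding its ends as punctures. Spin the edges around the closed geodesics in their forward directions [Th]. The result is a geodesic lamination whose complement consists of $N$ ideal triangles. We call it, and its preimage in $\mathbb H$, a *tiling*. The ideal triangles are its *tiles*. Two tilings are *transverse* if they have no closed leaf in common.

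The lifts of the closed leaves are called *axes*. Every vertex of a tile is the forward end of an axis. Each axis is approached from both sides by leaves sharing its forward end, and every other leaf separates two adjacent tiles. A tiling is invariant under the Dehn twists along its closed leaves. Leaves of transverse tilings have no common endpoint.

Fix a set $\mathcal O$ of oriented simple closed geodesics in which no geodesic occurs with both orientations. We use only tilings whose closed leaves belong to $\mathcal O$. Let $\Xi\subset\partial\mathbb H$ be the set of forward ends of the lifts of members of $\mathcal O$. No point of $\Xi$ is the backward end of an axis.

A *$q$-cochain* is an alternating real function on $\Xi^{q+1}$. When its arguments are compared with vertices of tiles, we push the arguments infinitesimally counterclockwise, so that no coincidences occur. Arcs and triples of points of $\partial\mathbb H$ are always read counterclockwise. Two triples are *linked* if their points alternate on the circle.

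**Lemma 1.3.** *Let $\lambda$ be a tiling. Let $T$ be a triple of distinct points, pushed as above, none of which is the backward end of an axis of $\lambda$. Then exactly one tile $\lambda(T)$ of $\lambda$ is linked with $T$.*

*Proof.* If one tile is linked with $T$, any other tile lies in a closed arc containing only one point of $T$. This gives uniqueness.

For a leaf $l$, let $H_l$ be the closed half-plane bounded by $l$ whose ideal arc contains at least two points of $T$. Any two of these half-planes meet, so their open complements are pairwise nested or disjoint. Each $H_l$ meets the disc inscribed in the ideal triangle $T$. That disc is compact and connected, so the complements cannot cover it. Hence some point $p$ lies in every $H_l$.

The point $p$ is not on an axis $l$. Otherwise a nearby leaf $l'\subset H_l$ with the same forward end would divide $T$ in the same way, and $p\notin H_{l'}$. If $p$ is inside a tile, take that tile. If $p$ is on an isolated leaf $l$, take the adjacent tile in $H_l$. Each side of the chosen tile cuts off at most one point of $T$, hence exactly one. **Q.E.D.**

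**Lemma 1.4.** *Let $\theta$ be a $\Gamma$-invariant $2$-cocycle. Let $(\rho_\xi)_{\xi\in\Xi}$ be a smooth, locally finite, $\Gamma$-equivariant partition of unity on $\mathbb H$. For any tiling $\lambda$,*
$$\int_Y\sum\theta(\xi_0,\xi_1,\xi_2)\,\rho_{\xi_0}\,d\rho_{\xi_1}\wedge d\rho_{\xi_2}=\sum_{T\in\lambda/\Gamma}\theta(T),$$
*where the last sum is over the $N$ tiles.*

*Proof.* The integrand is the pullback of a closed form under an equivariant map from $\mathbb H$ to the simplex with vertex set $\Xi$. Any two such maps are joined by a linear homotopy, so the integral does not depend on the map.

Remove thin collars of the closed leaves. What remains of each tile is a hexagon. Map each lifted collar to the forward end of its axis, and each remaining leaf segment to the corresponding edge of the simplex. Map each hexagon with degree one onto the face spanned by the vertices of its tile $T$. This hexagon contributes $\theta(T)$. **Q.E.D.**

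## 2. The estimate for three tilings

For $q=2,4$, let $o_q$ be the $q$-cochain equal to $1$ on distinct points in counterclockwise order.

Take points $t_0,\dots,t_3$ in counterclockwise order, with indices modulo $4$. Put $I_j=(t_j,t_{j+1})$ and $T_j=(t_{j-1},t_j,t_{j+1})$. A tile is *of kind $j$* if it has a vertex in each of $I_{j-1},I_j,I_{j+1}$. The tiles linked with $T_j$ are those of kind $j-1$ or $j$. By Lemma 1.3, a tiling $\lambda$ has exactly two tiles of these four kinds, and their kinds are either $0,2$ or $1,3$. We set
$$\beta_\lambda(t_0,t_1,t_2,t_3)=1\ \text{ in the first case},\qquad -1\ \text{ in the second}.$$
This defines a $3$-cochain. Its value is $1$ exactly when some leaf separates $t_0,t_1$ from $t_2,t_3$.

**Lemma 2.1.** $\delta\beta_\lambda=o_4$.

*Proof.* Take five points $t_0,\dots,t_4$ in counterclockwise order. Let $U$ count the tiles with vertices in three consecutive arcs, and let $V$ count the other tiles with vertices in three different arcs. Lemma 1.3, applied to the five consecutive triples of points, gives $2U+V=5$. Applied to the other five triples, it gives $U+3V=5$. Hence $U=2$, and
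$$\delta\beta_\lambda(t_0,\dots,t_4)=\sum_{j\bmod5}\beta_\lambda(t_j,t_{j+1},t_{j+2},t_{j+3})=5-2U=1.$$
**Q.E.D.**

Let $A,B$ be disjoint triples, both linked with a triple $T$. Give each of the three arcs of $T$ the sign $+1$ if the point of $A$ in it precedes the point of $B$, and $-1$ otherwise. Denote the sum of these signs by $\epsilon(T;A,B)$ and their product by $\pi(T;A,B)$. The triples $A$ and $B$ are linked exactly when the three signs agree.

Let $\lambda,\mu$ be transverse tilings. For a tile $M$ of either one, let $M^*$ be the tile of the other that is linked with $M$. We define a $2$-cochain by
$$\Phi_{\lambda\mu}(T)=\epsilon(A;A^*,T)-\epsilon(B;B^*,T)-\pi(T;A,B),\qquad A=\lambda(T),\quad B=\mu(T).\tag{1}$$
Then $\Phi_{\mu\lambda}=-\Phi_{\lambda\mu}$. We call $T$ *positive*, *negative* or *mixed* according as $\epsilon(T;A,B)$ is $3$, $-3$ or $\pm1$. In the first two cases $A^*=B$, and $\Phi_{\lambda\mu}(T)$ equals $5$ and $-5$ respectively.

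**Lemma 2.2.** $\delta\Phi_{\lambda\mu}=2(\beta_\lambda-\beta_\mu)$.

*Proof.* We must compute $\sum_j(-1)^j\Phi_{\lambda\mu}(T_j)$. For a tile $M$ of kind $j$, put $n(M)=1$ if $M^*$ has a vertex in $I_{j+2}$, and $n(M)=0$ otherwise. Then
$$\epsilon(M;M^*,T_j)-\epsilon(M;M^*,T_{j+1})=2n(M).\tag{2}$$

*Case I: $\beta_\lambda=\beta_\mu$.* After rotating the indices, we have tiles $A_0,A_2$ of $\lambda$ and $B_0,B_2$ of $\mu$ of the indicated kinds. The $\pi$-terms cancel in pairs. By (2), the sum is
$$2\bigl(n(A_0)+n(A_2)-n(B_0)-n(B_2)\bigr).$$
Suppose $A_0^*$ has a vertex in $I_2$. It does not cross $B_0$, so it has no vertex in $I_0$. Being linked with $A_0$, it then has vertices in $I_1$ and $I_3$, so it is $B_2$. Thus $n(A_0)=1$ exactly when $A_0$ and $B_2$ are linked. By symmetry $n(A_0)=n(B_2)$ and $n(A_2)=n(B_0)$, and the sum is $0$.

*Case II: $\beta_\lambda\ne\beta_\mu$.* We may assume $\beta_\lambda=1$. Let $M_j$ be the tile of kind $j$; it belongs to $\lambda$ for even $j$ and to $\mu$ for odd $j$. By (2), the sum is
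$$\sum_j\bigl(2n(M_j)+\pi(T_j;M_{j-1},M_j)\bigr).\tag{3}$$
Write $M_j=(l_j,c_j,r_j)$ with $l_j\in I_{j-1}$, $c_j\in I_j$, $r_j\in I_{j+1}$. Let $p_j,q_j\in\{0,1\}$ be the truth values of $l_j<c_{j-1}$ and of $c_j<r_{j-1}$. The three signs of $(T_j;M_{j-1},M_j)$ are $(-1)^{p_j}$, $(-1)^{q_j}$ and $-1$. Hence $M_{j-1}$ and $M_j$ are linked exactly when $p_j=q_j=1$, and
$$\pi(T_j;M_{j-1},M_j)=-1+2p_j(1-q_j)+2q_j(1-p_j).\tag{4}$$
We claim that
$$n(M_j)=1-p_{j+1}(1-q_{j+1})-q_j(1-p_j).\tag{5}$$
Note that $r_{j-1}\le l_{j+1}$ in $I_j$, and that $M_j^*$ crosses neither $M_{j-1}$ nor $M_{j+1}$. There are three possibilities.

* If $r_{j-1}<c_j<l_{j+1}$, then $p_{j+1}=q_j=0$. The tile $M_j^*$ has vertices in $(l_j,c_j)$ and $(c_j,r_j)$, so it lies between $M_{j-1}$ and $M_{j+1}$. Its third vertex is then in $I_{j+2}$, and $n(M_j)=1$.
* If $c_j>l_{j+1}$, then $p_{j+1}=1$ and $q_j=0$. The tile $M_j^*$ lies in $[l_{j+1},r_{j+1}]$ and has a vertex in $I_j$. It has a vertex in $I_{j+2}$ exactly when it equals $M_{j+1}$. So $n(M_j)=q_{j+1}$.
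* If $c_j<r_{j-1}$, the mirror argument gives $n(M_j)=p_j$.

This proves (5). By (4) and (5), the sum (3) equals $4$. **Q.E.D.**

Suppose now that a finite group $H$ of order $m$ acts on $Y$ by orientation-preserving isometries. Assume that $X=Y/H$ has genus $g\ge2$, and that $Y\to X$ has $n$ branch points, all of index $3$. Then
$$N=m\left(4g-4+\tfrac43n\right).$$
Let $\lambda,\mu,\nu$ be pairwise transverse $H$-invariant tilings, and put
$$W=\sum_{T\in\nu/\Gamma}\Phi_{\lambda\mu}(T).$$
A ramification point cannot lie on a leaf, since the rotated leaves would cross. So it is the center of a rotation-invariant tile in each tiling, and these three tiles are pairwise linked. Put $\omega_i=1$ or $-1$ according as the tiles of $\nu$ centered over the $i$-th branch point are positive or negative.

**Proposition 2.3.** $\displaystyle\ \frac Wm-\frac83\sum_{i=1}^n\omega_i\le4(5g-5+n)$.

*Proof.* All constructions are made in $\mathbb H$, equivariantly for the orbifold fundamental group of $X$.

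*Step 1: two foliations.* A tile $A$ of $\lambda$ meets $A^*$ in a hexagon. The rest of $A$ consists of three spikes, which we foliate by geodesic rays to their vertices. Do the same for $\mu$. Together with the leaves of the tilings, this gives two transverse foliations outside the hexagons. Fill in each hexagon with the standard pair of transverse foliations having one common three-pronged singularity.

Every tile of $\lambda$ or $\mu$ now has a singular point, with three prongs running to its vertices. If a tile of $\lambda$ and a tile of $\mu$ meet and are not linked, their intersection is a quadrilateral in which one prong of each crosses the other.

*Step 2: signs.* A *crossing* is an intersection point of a leaf of $\lambda$ and a leaf of $\mu$. List the four ends counterclockwise, starting with an end of the leaf of $\lambda$. Give the crossing the sign $\beta_\nu$ of this quadruple; Lemma 1.3 applies to these ends by transversality. Since linking is an open condition, the sign is locally constant on the set of crossings. The prongs cut each hexagon and each quadrilateral into quadrants. Each quadrant has one crossing as a corner, and we give it the sign of that crossing.

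We determine where the sign changes. Let $A=(x,y,z)$ be a tile of $\lambda$, and let $T=\nu(A)$, with cyclic order $x,t_1,y,t_2,z,t_3$. Let $l$ be a leaf of $\mu$ with ends $u\in(x,y)$ and $v\in(z,x)$. Its crossings with the sides of $A$ have signs $\beta_\nu(x,u,y,v)$ and $\beta_\nu(x,u,z,v)$. These are as follows.

| | $v<t_3$ | $v>t_3$ |
|---|---|---|
| $u<t_1$ | both $+$ | equal |
| $u>t_1$ | opposite | both $-$ |

Three entries are read off from the sides of $T$. In the entry "equal", the tile $\nu(v,x,u)$ lies in $[t_3,t_1]$ and determines both signs. In particular, if $T$ is positive or negative, all six quadrants at the singular point of $A$ have the sign of $T$.

In the entry "opposite", $l$ separates $t_2$ from $t_1,t_3$. Hence $B=\mu(T)$ lies on the side of $l$ containing $x$ and has no vertex in $(y,z)$, so $T$ is mixed. For any mixed $T$, with $B=(x',y',z')$, the cyclic order is
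$$x,\ t_1,\ x',\ y,\ t_2,\ z,\ y',\ t_3,\ z'\tag{6}$$
up to relabeling and reflection. Opposite signs then occur only on the spike toward $x$. They occur exactly for the side $x'y'$ of $B$ and for the leaves that cross this spike before it.

Let $L_T$ be the path that starts at the singular point of $A$, follows the prong toward $x$ until it meets the prong of $B$ toward $x'$, and follows the latter back to the singular point of $B$. The same analysis applies with $\lambda$ and $\mu$ interchanged. So the signs extend to a locally constant function on the complement of the paths $L_T$, and this function changes across each path.

*Step 3: the negative region.* Let $A,B$ be linked tiles of $\lambda,\mu$. If $\nu(A)=\nu(B)$, no path ends at their singular point. Otherwise both $\nu(A)$ and $\nu(B)$ are mixed, and exactly two path ends meet there.

Distinct paths have no other intersections. Indeed, suppose $L_T$ and $L_{T'}$ meet in a quadrilateral $A\cap B$, where $T=\nu(A)$ and $T'=\nu(B)$. If either path turns there, then $T=T'$. Otherwise both pass through. Up to reflection, the vertices of $A$ and $B$ are in the order $x,x',y,z,y',z'$. By the table, $T$ has vertices in $(y,z)$ and $(z',x)$, while $T'$ has vertices in $(x',y)$ and $(y',z')$. Then $T$ and $T'$ cross, which is impossible.

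Thus the closure of the negative region is a compact $H$-invariant subsurface $Y_-\subset Y$, bounded by the paths $L_T$. Let $N_-$ and $N_0$ be the numbers of negative and mixed tiles of $\nu$ on $Y$. The interior of $Y_-$ contains $N_-$ singular points. The Poincaré–Hopf formula gives
$$2\chi_{\rm top}(Y_-)=-N_-+\sum_{\text{corners}}\left(1-\frac q2\right),\tag{7}$$
where $q$ is the number of negative quadrants at the corner.

*Step 4: the corners.* Consider first the turning point of $L_T$. In the order (6) we have $\pi(T;A,B)=1$. Both crossings on $x'z'$ are negative, and so is one of the two on $x'y'$. Reflection reverses all signs. So in either case
$$q=2+\pi(T;A,B).\tag{8}$$

Next consider a singular point on the boundary. It belongs to linked tiles $A=(p_1,p_3,p_5)$ and $B=(p_2,p_4,p_6)$, with $p_1,\dots,p_6$ in counterclockwise order and $T=\nu(A)\ne T'=\nu(B)$. The side of $T$ facing $T'$ cuts off one vertex of $A$, say $p_1$. It must also cut off two vertices of $B$, namely $p_6$ and $p_2$. Hence both $T$ and $T'$ have vertices in $(p_2,p_3)$ and $(p_5,p_6)$.

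Put $a=1$ if the third vertex of $T$ follows $p_4$, and $a=-1$ otherwise. Put $a'=1$ if the third vertex of $T'$ precedes $p_1$, and $a'=-1$ otherwise. Then $a=\epsilon(A;B,T)$ and $a'=-\epsilon(B;A,T')$. The corners of the hexagon have signs $(-1)^{j+1}\beta_\nu(p_j,\dots,p_{j+3})$. For $j=1,\dots,6$ these are $1,a,a,-1,a',a'$. Hence
$$q=3-\epsilon(A;A^*,T)+\epsilon(B;B^*,T').\tag{9}$$

*Step 5: the count.* Each term of (1), for each mixed tile, occurs exactly once in (8) or (9). So (7) becomes
$$\sum_{T\text{ mixed}}\Phi_{\lambda\mu}(T)=4\chi_{\rm top}(Y_-)+2N_-+N_0 .$$
Adding the positive and negative tiles, we obtain
$$W=5N-8N_--4N_0+4\chi_{\rm top}(Y_-).\tag{10}$$

Let $n_-$ be the number of $i$ with $\omega_i=-1$, and put $X_-=Y_-/H$. Then
$$N_-\ge\tfrac13mn_-,\qquad \chi_{\rm top}(Y_-)=m\chi_{\rm top}(X_-)-\tfrac23mn_-.$$
A tile with nontrivial stabilizer is centered at a ramification point, so $H$ acts freely on the mixed tiles. Hence $X_-$ has at most $N_0/m$ boundary circles. A component with boundary has Euler characteristic at most $1$, and a closed component would be $X$. Therefore $\chi_{\rm top}(X_-)\le N_0/m$, and (10) gives
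$$\frac Wm\le20(g-1)+\frac{20}3n-\frac{16}3n_-.$$
Since $\sum\omega_i=n-2n_-$, this is the assertion. **Q.E.D.**

## 3. Proof of the inequalities for semistable curves

Let $f':S'\to C$ be as in Lemma 1.1, and put $Z=f'^{-1}(\Sigma)$. Let $Y$ be a fiber over $C^0$, and let $X=Y/H$.

Consider the simple closed geodesics of $Y$ that are disjoint from or equal to each of their $H$-translates. Their $H$-orbits correspond to the isotopy classes of essential, nonperipheral simple closed curves on $X\setminus D$. No monodromy transformation reverses such a curve. Indeed, it would negate the class of a nonseparating curve, or interchange the two sides of a separating one, and both contradict Lemma 1.1(iii).

So we can orient these geodesics invariantly under $H$ and under monodromy. We take them as the set $\mathcal O$ on every fiber over $C^0$. It contains the vanishing cycles of $f'$.

Every nonempty $H$-invariant family of disjoint members of $\mathcal O$ is the set of closed leaves of an $H$-invariant tiling. To see this, cut the complementary pieces in $X$ into ideal triangles and monogons, each branch point lying in its own monogon. The monogons lift to triangles.

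For $x\in S'\setminus Z$, identify the circle at infinity of the fiber with its unit tangent circle at $x$. The sets $\Xi$ then form a locally constant sheaf of sets on $S'\setminus Z$. Since uniformization depends continuously on the fiber, its local sections are continuous nowhere vanishing sections of $K_{S'/C}^{-1}$. Two sections over a connected set agree everywhere or nowhere.

**Lemma 3.1.** *Every point of $S'$ has a neighborhood $U$ such that $\Xi$ has a section on $U\setminus Z$. For small $U$, the quotient of any such section by a frame of $K_{S'/C}^{-1}$ on $U$ has a continuous logarithm on $U\setminus Z$.*

*Proof.* Two distinct sections never point in the same direction, so it suffices to find one section with a logarithm. Only points of singular fibers need attention.

Near a node $zw=t$, the nearby fibers meet $U$ in annuli. These are essential because $f'$ is semistable. Write $z=e^{2\pi i\zeta}$. After interchanging $z$ and $w$ if necessary, $\zeta\mapsto\zeta+1$ is the forward direction of the vanishing cycle. Identify the universal cover of the fiber with a horizontal strip, so that this cycle acts as translation by $1$. The inclusion of the annulus lifts to an injective holomorphic map $G_t$ with $G_t(\zeta+1)=G_t(\zeta)+1$.

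The end $+\infty$ of the strip defines a section of $\Xi$. In the strip, the direction toward $+\infty$ has positive real part. Also $\partial_\zeta=2\pi iz\partial_z$ extends to a frame of $K^{-1}_{S'/C}$. So we only need a logarithm of $G_t'$. The function
$$\frac{G_t(\zeta')-G_t(\zeta)}{\zeta'-\zeta}$$
has no zeros on its simply connected domain, and it equals $1$ when $\zeta'=\zeta+1$. Take the logarithm that vanishes there, and restrict it to $\zeta'=\zeta$. The result is periodic in $\zeta$ and continuous in $t$, as required.

Any other point of a singular fiber can be joined to a point near a node by an arc in the smooth part of that fiber. The section and its logarithm continue along a neighborhood of this arc. **Q.E.D.**

Choose a finite cover $(U_i)$ of $S'$ with sections $\xi_i$ as in Lemma 3.1, and a subordinate partition of unity $(\rho_i)$. A divisor does not locally disconnect a complex manifold. Hence locally constant functions such as $o_2(\xi_i,\xi_j,\xi_k)$ extend across $Z$. We pass from Čech cochains to differential forms by $c\mapsto\sum c_{i_0\dots i_q}\rho_{i_0}d\rho_{i_1}\wedge\dots\wedge d\rho_{i_q}$.

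**Lemma 3.2.** *The cocycle $\frac12o_2(\xi_i,\xi_j,\xi_k)$ represents $c_1(K_{S'/C})$, and $\frac1{12}o_4(\xi_{i_0},\dots,\xi_{i_4})$ represents its square.*

*Proof.* Let $2\pi\theta_{ij}\in[0,2\pi)$ be the counterclockwise angle from $\xi_i$ to $\xi_j$. Correct $2\pi\theta_{ij}$ by the imaginary parts of the logarithms in Lemma 3.1. This gives a continuous argument of the transition function of $K_{S'/C}^{-1}$, which extends across $Z$. The corrections cancel in $\delta\theta$, so $\delta\theta$ represents $c_1(K_{S'/C}^{-1})$.

Put $\eta_{ij}=\frac12$ where $\xi_i\ne\xi_j$, and $\eta_{ij}=0$ elsewhere. Then $\eta$ is locally constant, and $\delta\theta=\delta\eta-\frac12o_2$. This proves the first statement. The sign agrees with Lemma 1.4, which gives degree $N/2=2g(Y)-2$ on a fiber.

The cup square of $o_2$ is cohomologous to its alternation. On five points in counterclockwise order, each choice of the middle argument contributes $8(1-1+1)=8$ to the alternating sum. So the alternation is $\frac{40}{120}o_4=\frac13o_4$. **Q.E.D.**

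Next we triangulate $C$, allowing multiple edges but no loops. The curve $y^{2b+1}=x(x-1)$ shows that a surface of genus $b$ has such a triangulation with three vertices and $4b+2$ triangles. Subdivide a triangle at an interior point, and do this $|\Sigma|$ times. Then subdivide $|\Sigma|$ different triangles once more, and place these last vertices at the points of $\Sigma$. No two points of $\Sigma$ are adjacent, and the number of triangles is
$$2(\chi+|\Sigma|+3).\tag{11}$$

Let $V_v$ be the open star of a vertex $v$. We choose a locally constant family $\lambda_v$ of $H$-invariant tilings on the fibers over $V_v\cap C^0$. If $v$ is a critical value, we take the vanishing cycles as closed leaves. The local monodromy is a product of Dehn twists along them, so it preserves the tiling. At the remaining vertices we choose the closed leaves one vertex at a time, avoiding the finitely many curves transported from neighboring vertices. Then the tilings at the two ends of every edge are transverse.

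For a triangle $\sigma$ with vertices $v_0,v_1,v_2$ in counterclockwise order, let $W_\sigma$ and $\omega_{i,\sigma}$ be the numbers attached in Section 2 to $(\lambda_{v_0},\lambda_{v_1},\lambda_{v_2})$.

**Proposition 3.3.** $\displaystyle\ 24K^2_{S'/C}=\sum_\sigma W_\sigma\ $ *and* $\displaystyle\ 6K_{S'/C}E_i'=\sum_\sigma\omega_{i,\sigma}$.

*Proof.* Let $(\varphi_v)$ be a partition of unity subordinate to $(V_v)$, pulled back to $S'$. For a family $F(v_0,\dots,v_p;i_0,\dots,i_q)$ of locally constant functions on the corresponding intersections, put
$$F^\sharp=\sum F\ \varphi_{v_0}d\varphi_{v_1}\wedge\dots\wedge d\varphi_{v_p}\wedge\rho_{i_0}d\rho_{i_1}\wedge\dots\wedge d\rho_{i_q}.$$
If $\delta'$ and $\delta''$ are the coboundaries in the two sets of indices, then $dF^\sharp=(\delta'F)^\sharp+(-1)^p(\delta''F)^\sharp$.

Apply this to $\beta=\beta_{\lambda_v}(\xi_{i_0},\dots,\xi_{i_3})$ and $\Phi=\Phi_{\lambda_v\lambda_w}(\xi_{i_0},\xi_{i_1},\xi_{i_2})$, with $\Phi=0$ for $v=w$. These functions extend across $Z$, so the forms are smooth on $S'$. Lemmas 2.1 and 2.2 give
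$$d\beta^\sharp=(\delta'\beta)^\sharp+o_4^\sharp,\qquad d\Phi^\sharp=(\delta'\Phi)^\sharp+2(\delta'\beta)^\sharp .$$
By Stokes' theorem and Lemma 3.2,
$$24K^2_{S'/C}=2\int_{S'}o_4^\sharp=\int_{S'}(\delta'\Phi)^\sharp .$$

Let $\sigma$ carry the tilings $\lambda,\mu,\nu$. By Lemma 2.2, $\theta=\Phi_{\mu\nu}-\Phi_{\lambda\nu}+\Phi_{\lambda\mu}$ is a cocycle. Over $\sigma$, the last integrand is the product of $2\,d\varphi_{v_1}\wedge d\varphi_{v_2}$ and the form attached to $\theta$. The first factor has integral $1$ over $\sigma$. By Lemma 1.4, the second has integral $\sum_{T\in\nu/\Gamma}\theta(T)$ over each fiber. A tile $T$ of $\nu$, once pushed counterclockwise, is positive for both $(\mu,\nu)$ and $(\lambda,\nu)$. Hence $\theta(T)=5-5+\Phi_{\lambda\mu}(T)$, and $\sigma$ contributes $W_\sigma$.

For the second formula, consider the tile of $\lambda_v$ centered on $E_i'$. Its vertices give three unit vectors at mutual angles $2\pi/3$. Their common cube is a section of $K_{S'/C}^{-3}|_{E_i'}$ over $V_v\cap C^0$.

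By Lemma 3.1, the local monodromy along $E_i'$ fixes a point of the circle at infinity. It preserves the cyclic order, so it fixes each of the three vertices. The logarithm statement of that lemma therefore applies to these vectors along $E_i'$. Over $\sigma$, the three cubes are distinct and have cyclic order $\omega_{i,\sigma}$. The first part of the proof of Lemma 3.2 now gives $3K_{S'/C}E_i'=\frac12\sum_\sigma\omega_{i,\sigma}$. **Q.E.D.**

*Proof of the inequality in Theorem B.* After a $\Sigma$-base change, $D$ is a sum of sections that meet only over $\Sigma$. We separate them by blowing up their intersection points. These are smooth points of the fibers, so the fibration stays nodal. Blowing up a point on $r\ge2$ sections increases $2K_{S/C}D+3K^2_{S/C}$ by $2r-3>0$. Hence it suffices to treat the blown-up surface. On it, every vertical $(-1)$-curve meets at least two sections, so Lemma 1.1 applies.

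By Lemma 1.1(ii) and Proposition 3.3,
$$16K_{S/C}D+24K^2_{S/C}=\sum_\sigma\Bigl(\frac{W_\sigma}m-\frac83\sum_i\omega_{i,\sigma}\Bigr),\qquad 2K_{S/C}E_i=\sum_\sigma\omega_{i,\sigma}.$$
Proposition 2.3 and (11) give
$$2K_{S/C}D+3K^2_{S/C}\le(5g-5+n)(\chi+|\Sigma|+3),\qquad K_{S/C}E_i\le\chi+|\Sigma|+3 .$$
Apply these inequalities after a $\Sigma$-base change of degree at least $e$, with all ramification indices over $\Sigma$ divisible by $e$, and divide by the degree. The term $|\Sigma|+3$ is replaced by at most $(|\Sigma|+3)/e$. Letting $e\to\infty$, we obtain the inequality of Theorem B, and also $K_{S/C}E_i\le\chi$. **Q.E.D.**

*Proof of the inequality in Theorem A for semistable $f$.* *Case I: $P$ is rational.* Let $E$ be the section. The cases $n=1$ and $n=0$ above give
$$K_{S/C}E\le\chi,\qquad 2K_{S/C}E+3K^2_{S/C}\le(5g-4)\chi,\qquad 3K^2_{S/C}\le(5g-5)\chi .$$
For $\tau\le\frac32$, add the first two with weights $1-\frac{2\tau}3$ and $\frac\tau3$. For $\tau\ge\frac32$, add the last two with weights $\frac12$ and $\frac\tau3-\frac12$. In both cases,
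$$K_{S/C}E+\tau K^2_{S/C}\le\gamma(\tau)\chi .\tag{12}$$
This holds for every $\Sigma$ that contains the critical values and has $\chi\ge0$. A non-trivial fibration has $2b-2+s\ge0$ ([Ta], §1), so we may take $\Sigma$ to be the set of critical values.

*Case II: $P$ is arbitrary.* Let $\Sigma_P\subset\widetilde E_P$ be the preimage of the critical values. By the Hurwitz formula,
$$0\le2g(\widetilde E_P)-2+|\Sigma_P|\le[k(P):k]\,(d(P)+s).\tag{13}$$
The pullback of $f$ to $\widetilde E_P$ has a section mapping birationally onto $E_P$. Apply (12) to it and divide by $[k(P):k]$. **Q.E.D.**

## 4. Proof of Theorem A for non-semistable curves

Inequality (13) does not use semistability. Choose a $\Sigma_P$-base change $\hat C\to\widetilde E_P$ such that the relatively minimal model $\hat S\to\hat C$ of the pullback of $f$ is semistable. Let $M$ be the degree of $\hat C\to C$, and let $\hat E$ be the section given by $P$. By (12) and (13),
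$$K_{\hat S/\hat C}\hat E+\tau K^2_{\hat S/\hat C}\le M\gamma(\tau)(d(P)+s).\tag{14}$$

Take a smooth surface $S_1$ with a birational morphism $\rho:S_1\to\hat S$ such that the induced map $\Pi:S_1\to S$ is a morphism. Let $R_\rho$ and $R_\Pi$ be the ramification divisors. Then
$$\Pi^*K_S-\rho^*K_{\hat S}=R_\rho-R_\Pi .$$
This vertical divisor is $\rho$-nef because $f$ is relatively minimal, and its image under $\rho_*$ is $\le0$. Since the intersection form on the $\rho$-exceptional curves is negative definite, the divisor itself is $\le0$. Over the semistable fibers of $f$, the two relative canonical divisors have the same pullback. Therefore
$$L:=\Pi^*K_{S/C}\equiv L'-V,\qquad L'=\rho^*K_{\hat S/\hat C}+rF .$$
Here $V$ is effective and vertical, $F$ is a fiber, and $r$ is the degree of the part of the ramification divisor of $\hat C\to C$ lying over the non-semistable fibers. In particular $r<Ms'$.

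Both $L$ and $L'$ are nonnegative on vertical curves, so
$$MK^2_{S/C}=L^2\le LL'\le L'^2=K^2_{\hat S/\hat C}+(4g-4)r .$$
Intersecting with the strict transform of $\hat E$ gives
$$Mh_K(P)\le K_{\hat S/\hat C}\hat E+r .$$
Together with (14) and $r<Ms'$, these give the last inequality of Theorem A. **Q.E.D.**

## 5. Fibrations attaining equality

Fix $g\ge2$ and $a\in\{0,1\}$. On a curve $X$ of genus $g$ with a point $p$, the system $|2K_X+ap|$ has no base points. So there is a quadratic differential with $a$ simple poles and $4g-4+a$ simple zeros.

Triangulate its flat metric by saddle connections. The gluing conditions are linear equations with integer coefficients in the edge vectors. After a small perturbation and a dilation, we may therefore assume that all edge vectors lie in $2\mathbb Z[i]$. The cone angles do not change. The flat coordinate now defines a holomorphic map
$$X\longrightarrow\mathbb C/(z\sim\pm z+2\mathbb Z[i])=\mathbb P^1,$$
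branched only over the four images of $\mathbb Z[i]$.

Let $\ell$ be its degree, and let $e_j$ be the ramification indices over these four points, so that $\sum e_j=4\ell$. Exactly $a$ of the $e_j$ equal $1$, exactly $4g-4+a$ equal $3$, and the others equal $2$. A further dilation makes the number of indices equal to $2$ as large as we wish.

Now move the four branch points. After a finite base change $C\to\overline M_{0,4}$ of some degree $M$, étale over $M_{0,4}$, we obtain a family of admissible covers $\phi:\mathcal X\to\mathcal P$ in the sense of [HM]. Here $\mathcal P$ is the pullback of the universal curve, with its sections $D_1,\dots,D_4$. We may assume that their preimages are disjoint sections $E_j$. If $\Sigma$ is the preimage of the three boundary points, then $\chi=M$.

We have
$$K_{\mathcal X/C}+\sum E_j=\phi^*\Bigl(K_{\mathcal P/C}+\sum D_i\Bigr),\qquad\Bigl(K_{\mathcal P/C}+\sum D_i\Bigr)^2=M,\qquad D_i^2=-M .$$
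It follows that
$$K_{\mathcal X/C}E_j=-E_j^2=\frac\chi{e_j},\qquad K^2_{\mathcal X/C}=\chi\sum_j\Bigl(\frac{e_j}4-\frac1{e_j}\Bigr)=\frac{5g-5-a}3\,\chi .\tag{15}$$

The divisor $2K_{\mathcal P/C}+\sum D_i$ has degree $0$ on every fiber component. So on a fiber component of $\mathcal X$, the degree of $2K_{\mathcal X/C}$ equals that of $\sum(e_j-2)E_j$. This degree is even and at least $-1$, hence nonnegative. The minimal resolution $S$ of $\mathcal X$ is therefore semistable, with the same numbers (15). It is non-isotrivial because $K^2_{S/C}>0$.

For $a=1$, let $P$ be the section with $e_j=1$. Then
$$h_K(P)=\chi,\qquad K^2_{S/C}=\tfrac13(5g-6)\chi,$$
and (12) is an equality for $0\le\tau\le\frac32$.

For $a=0$, let $P$ be a section with $e_j=2$. Then
$$h_K(P)=\tfrac12\chi,\qquad K^2_{S/C}=\tfrac53(g-1)\chi,$$
and (12) is an equality for $\tau\ge\frac32$.

In both cases $d(P)+s\le\chi$, so the inequality of Theorem A forces $d(P)+s=\chi$. Thus equality holds in Theorem A. Finally, for $a=0$, any sum $D$ of $n$ sections with $e_j=2$ gives equality in Theorem B. This completes the proofs of both theorems. **Q.E.D.**
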